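\documentclass{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[parfill]{parskip}
\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{Theorem}[subsection]{Theorem}
\newtheorem{Lemma}[subsection]{Lemma}
\newtheorem{Corollary}[subsection]{Corollary}
\newtheorem{Proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{Remarks}[subsection]{Remarks}
\newtheorem{Example}[subsection]{Example}
\newtheorem{Note}[subsection]{Note}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Ga}{\mathbb{G}_{a}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\hh}{\hat{h}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bk}{\boldsymbol{\kappa}}
\newcommand{\be}{\mathbf{e}}

\title[Small points on products of Drinfeld modules]{Small points on products of Drinfeld modules: Explicit Manin--Mumford and Bogomolov bounds in arbitrary characteristic}
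\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Manin--Mumford and Bogomolov conjectures for subvarieties $X$ of a product of non-isotrivial Drinfeld modules, of generic or special characteristic and of arbitrary ranks. The points of small height on $X$ lie on finitely many cosets contained in $X$. Their total degree is bounded by an explicit polynomial in $\deg X$ that does not depend on the coefficients of the modules. For example, two Drinfeld modules of rank at most $r$ have either the same torsion points or at most $256\,q^{150r^{2}}$ in common.
\end{abstract}

\maketitle

\section{Introduction and notation}

\subsection{} Let $\G=\phi^{1}\times\dots\times\phi^{n}$ be a product of Drinfeld modules and $X$ a subvariety of the underlying affine space. The Manin--Mumford problem asks for the Zariski closure of the set of torsion points of $X$, and the Bogomolov problem asks the same for the points of small canonical height. We solve both whenever no factor comes from a finite field. The bounds we obtain
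\begin{itemize}
\item are explicit, and polynomial in the degree of $X$;
\item involve neither the coefficients of the $\phi^{i}$, nor the height of $X$, nor a field of definition; and
\item hold in special as well as in generic characteristic.
\end{itemize}
The precise statement is Theorem \ref{Main}.

\subsection{} The Manin--Mumford conjecture for Drinfeld modules is due to Denis \cite{De1}. Scanlon \cite{Sc} proved it for powers of one module of generic characteristic. Recently Binyamini, Novikov and Saettone \cite{BNS} treated products of two modules of equal rank, and Saettone \cite{Sa} pure uniformizable abelian Anderson modules, which include all products of equal rank. These theorems are qualitative and concern generic characteristic. Ghioca showed that the Bogomolov conjecture in generic characteristic would follow from an equidistribution statement \cite{Gh1}, and he dealt with modules defined over a finite field \cite{Gh2}, the case that we exclude. We know of no published explicit bound that is uniform in the modules, and of no published treatment of non-isotrivial modules of special characteristic.

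The classical model for our result is the theorem of Bombieri--Zannier \cite{BZ} and Schmidt \cite{Sch} on subvarieties of tori. Drinfeld modules, unlike tori, have moduli, so uniformity raises the kind of problem posed by Bogomolov, Fu and Tschinkel \cite{BFT} for pairs of elliptic curves and by DeMarco, Krieger and Ye \cite{DKY} for pairs of rational maps. For recent uniform results on complex rational maps, see \cite{GY} and \cite{JY}.

Our main tool is Proposition \ref{Relation}. It says that sufficiently many functions on a curve, which take small values at infinitely many common points, must satisfy a linear relation. It rests on the absolute values of torsion points at a single, suitably chosen place.

\subsection{} Let $\F=\F_{q}$, of characteristic $p$, let $A=\F[T]$, and let $L\supset\F$ be an algebraically closed field. A Drinfeld module $\psi$ of rank $s\geq1$ over $L$ is the $\F$-linear action $a\mapsto\psi_{a}$ of $A$ on $\Ga$ determined by
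\[
\psi_{T}(Z)=\theta Z+g_{1}Z^{q}+\dots+g_{s}Z^{q^{s}},\qquad g_{s}\neq0 .
\]
Its characteristic is \textbf{generic} if $\theta$ is transcendental over $\F$, and \textbf{special} otherwise. We impose no condition on $\theta$, which may even vary from factor to factor.

After rescaling the coordinate we may and will assume $g_{s}=1$. Then $\psi$ is \textbf{isotrivial} if all its coefficients lie in $\overline{\F}$. The torsion module $\psi_{\tor}$ consists of the points with finite orbit under $\psi_{T}$. It is infinite, since $\psi_{a}$ is separable whenever $a(\theta)\neq0$. We put $\G_{\tor}=\prod\phi^{i}_{\tor}\subset\Aff^{n}(L)$.

\subsection{}\label{Heights} A \textbf{constant field} is an algebraically closed subfield $k\subset L$ over which $L$ has transcendence degree one. Fix one, along with some $t\in L\smallsetminus k$. For a place $v$ of a finite extension $E$ of $k(t)$, trivial on $k$, put $\log|z|_{v}=-\operatorname{ord}_{v}(z)/[E:k(t)]$. Then $\sum_{v}\log|z|_{v}=0$ for $z\neq 0$. Define
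\[
\hh_{v}(z)=\lim_{m\to\infty}q^{-sm}\log^{+}|\psi_{T^{m}}(z)|_{v},\qquad
\rho_{v}=\max_{\psi_{T}(\omega)=0}\log^{+}|\omega|_{v},
\]
and
\[
h(z_{1},\dots,z_{N})=\sum_{v}\max_{i}\log^{+}|z_{i}|_{v},\qquad
\hh(z)=\sum_{v}\hh_{v}(z),\qquad H(\psi)=\sum_{v}\rho_{v}.
\]
These sums are independent of $E$, provided it contains the elements involved. The function $\hh$ is the canonical height of \cite{De2}, \cite{Po}, and $H(\psi)>0$ unless $\psi$ is defined over $k$.

On $\G$ we let $\hh$ be the sum of the canonical heights of the coordinates, and we write $X(\varepsilon)=\{\bx\in X(L)\mid\hh(\bx)\leq\varepsilon\}$. If no factor is isotrivial, $k$ can be chosen such that all $H(\phi^{i})$ are positive (Lemma \ref{Constants}).

\subsection{} A \textbf{coset} is a translate of a connected algebraic subgroup $U$ of $\Ga^{n}$; points are cosets. We call $U$ and its translates \textbf{special} if $U\cap\G_{\tor}$ is Zariski dense in $U$. Proposition \ref{Description} characterizes these subgroups by equations. A \textbf{torsion coset} is a special coset that contains a torsion point.

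\begin{Theorem}\label{Main}
Let $\G$ be a product of $n$ non-isotrivial Drinfeld modules $\phi^{i}$ of ranks $r_{i}\leq r$, and $k$ a constant field with $H_{0}\coloneqq\min_{i}H(\phi^{i})>0$. Let $X\subset\Aff^{n}$ be an irreducible closed subvariety of dimension $d$ and degree at most $D$. Put
\[
\Delta=n^{8}(q^{r}D)^{150r},\qquad C=(nq^{r}D)^{(151r)^{d}}.
\]
\begin{enumerate}[label=$\mathrm{(\roman*)}$]
\item If $X$ is not a special coset, then some polynomial of degree at most $\Delta$ vanishes on $X(\Delta^{-n}H_{0})$ but not on $X$. If $X$ is not a coset at all, $\Delta$ may be replaced by $n^{8}(qD)^{100r}$.
\item The set $X(C^{-n}H_{0})$ is covered by special cosets contained in $X$, whose degrees add up to at most $C$.
\item The Zariski closure of $X\cap\G_{\tor}$ is a union of torsion cosets, whose degrees add up to at most $C$.
\item Let $L=\overline{\F(t)}$. If $X(\varepsilon)$ is Zariski dense in $X$ for each $\varepsilon>0$, then $X$ is a torsion coset.
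\item Suppose that all factors have the same transcendental $\theta$, and let $m$ be a common multiple of the $r_{i}$. A connected algebraic subgroup is special if and only if it is stable under $\Phi=(\phi^{i}_{T^{m/r_{i}}})_{i}$. If the ranks agree, this holds if and only if it is an $A$-submodule.
\end{enumerate}
\end{Theorem}

\begin{Corollary}\label{Common}
Let $\phi$ and $\psi$ be any two Drinfeld modules over $L$ of rank at most $r$. Then either $\phi_{\tor}=\psi_{\tor}$, or
\[
\#(\phi_{\tor}\cap\psi_{\tor})\leq256\,q^{150r^{2}}.
\]
If both have the same transcendental $\theta$, the first alternative forces $\phi=\psi$.
\end{Corollary}

\begin{Remarks}
(i) In the corollary, $\phi_{T}$ and $\psi_{T}$ need not be monic.

(ii) A Drinfeld module over any other coefficient ring has the same torsion points as its restriction to a subring $\F[T]$. Hence the bounds apply to it, with $r$ the rank of the restriction.
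\end{Remarks}

\subsection{} Section \ref{S.Heights} contains preliminaries on heights. In Section \ref{S.Propagation} we consider a hypersurface with many small points, and show that its last coordinate is almost always small when the others are torsion. Sections \ref{S.Distribution} and \ref{S.Relations} lead to the linear relations mentioned above. Special subgroups are studied in Section \ref{S.Special}. The pieces are assembled in Section \ref{S.Hypersurfaces} for hypersurfaces and in Section \ref{S.Proof} in general. Section \ref{S.Examples} discusses how far the bounds might be improved.

\begin{Note}[on notation]
Throughout, $Q=q^{r}$. The letter $\psi$ denotes a module of rank $s\leq r$, and $R=q^{s}$ is the degree of $\psi_{T}$. The field $E$ of \ref{Heights} is tacitly enlarged to contain the finitely many elements under discussion. Products of additive polynomials are compositions.
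\end{Note}

\section{Heights}\label{S.Heights}

\subsection{}\label{Local} The definitions of $\hh_{v}$ and $\rho_{v}$ make sense for any non-archimedean absolute value $v$ on $L$. Clearly $\hh_{v}$ vanishes on $\psi_{\tor}$, is invariant under $\F^{*}$, and satisfies
\[
\hh_{v}(\psi_{T}(z))=R\,\hh_{v}(z),\qquad\hh_{v}(z+z')\leq\max(\hh_{v}(z),\hh_{v}(z')).
\]
Write $\psi_{T}(z)=\prod(z-\omega)$, with $R$ factors. If $\log|z|_{v}>\rho_{v}$, then $|\psi_{T}(z)|_{v}=|z|_{v}^{R}$. Otherwise $\log|\psi_{T}(z)|_{v}\leq R\rho_{v}$. Iteration gives
\begin{equation}\label{E.Max}
\max(\hh_{v}(z),\rho_{v})=\max(\log|z|_{v},\rho_{v}),
\end{equation}
and so $|h-\hh|\leq H(\psi)$.

If $\hh_{v}(z)\leq\rho_{v}/2$, then \eqref{E.Max} yields $\log|\psi_{T}(z)|_{v}\leq R\rho_{v}/2$. Looking at the smallest factor, we find
\begin{equation}\label{E.Near}
\hh_{v}(z)\leq\rho_{v}/2\ \Longrightarrow\ \log|z-\omega|_{v}\leq\rho_{v}/2\ \text{ for some root $\omega$ of $\psi_{T}$}.
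\end{equation}

\begin{Lemma}\label{Constants}
\begin{enumerate}[label=$\mathrm{(\roman*)}$]
\item For finitely many non-isotrivial modules there is a constant field such that all of them have $H>0$.
\item If $L$ has finite transcendence degree and $z\notin\psi_{\tor}$, there is a constant field such that $\hh(z)>0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Pick a transcendental coefficient of each module, and let $k$ be a maximal algebraically closed subfield containing none of them. Suppose $x,y\in L$ were algebraically independent over $k$. The infinitely many fields $\overline{k(x+cy)}$, $c\in k$, meet pairwise in $k$. So one of them would avoid our coefficients, contrary to maximality.

(ii) Let $V$ be a normal projective variety over $\F$ whose function field contains $z$ and the roots of $\psi_{T}$, and has algebraic closure $L$. Suppose $\hh_{w}(z)=0$ for all prime divisors $w$ of $V$. By \eqref{E.Max}, the orbit of $z$ then lies in the space of sections of a fixed divisor. That space is finite, a contradiction. So $\hh_{w}(z)>0$ for some $w$.

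Lift a transcendence basis of the residue field of $w$, and let $k$ be the algebraic closure of the field it generates. This is a constant field, and any extension of $w$ to $L$ is trivial on it.
\end{proof}

The next lemma is a case of the absolute Siegel lemma of Roy and Thunder \cite{RT}, which has a short proof in characteristic $p$.

\begin{Lemma}\label{Siegel}
Consider $N$ homogeneous linear equations in $N'>N$ unknowns, the family of whose coefficients has height $h_{0}$. For each $\varepsilon>0$ there is a non-zero solution over $L$ of height at most $Nh_{0}/(N'-N)+\varepsilon$.
\end{Lemma}

\begin{proof}
Let $E$ have genus $g$ and degree $e$ over $k(t)$. The poles of the coefficients are bounded by an effective divisor of degree $eh_{0}$. We seek the unknowns in the Riemann--Roch space of an effective divisor of degree $a=\lceil Neh_{0}/(N'-N)\rceil+2g$. As
\[
N'(a+1-g)>N(a+eh_{0}+1-g),
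\]
there is a non-zero solution, and its height is at most $a/e$. Replacing $E$ by $E^{1/p^{j}}$ preserves $g$ and makes $e$ arbitrarily large.
\end{proof}

\section{Propagation of smallness}\label{S.Propagation}

\subsection{}\label{Setting} Consider $\phi^{1}\times\dots\times\phi^{d}\times\psi$ with coordinates $(\bx,y)$, where $1\leq d<n$ and all ranks are at most $r$. Let $X$ be the hypersurface of an irreducible polynomial $F$ of degree at most $D$. Assume that $F$ has degree $\delta\geq1$ in $y$, with leading coefficient $F_{\delta}(\bx)$. Let $H>0$ be an upper bound for $H(\psi)$ and the $H(\phi^{i})$. We use the condition
\begin{equation}\tag{$*_{\Delta}$}
\text{each polynomial of degree $\leq\Delta$ that vanishes on $X(\Delta^{-n}H)$ vanishes on $X$.}
\end{equation}
The following proposition plays the part usually taken by Zhang's inequality on successive minima \cite{Zh}. Polynomial bases built from iterates, as in its proof, appear in \cite{Ba}.

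\begin{Proposition}\label{Transfer}
Let $S\geq(8nQD)^{3}$, and suppose that $(*_{\Delta})$ holds for some $\Delta\geq9n^{2}QD^{2}S^{2}$. Then there is a non-zero $f\in L[X]$ such that
\[
(\bx,y)\in X,\quad\bx\text{ torsion},\quad f(\bx,y)\neq0\quad\Longrightarrow\quad\hh(y)\leq H/S .
\]
\end{Proposition}

\begin{proof}
(i) Choose $m$ with $S^{2}\leq R^{m}<QS^{2}$, and let $M=2^{\mu}$ be the least power of $2$ with $M\geq3dDR^{m}$. Then $M<6nQDS^{2}$, so that
\begin{equation}\label{E.Sizes}
M\leq S^{3},\qquad nM\leq\Delta,\qquad\tfrac32DM^{d+1}\leq\Delta^{n}.
\end{equation}
For $0\leq a<M$ with digits $e_{j}$ in base $q^{r_{i}}$, put $P_{i,a}(x)=\prod_{j}\phi^{i}_{T^{j}}(x)^{e_{j}}$, an ordinary product of degree $a$. There are at most $\mu$ digits. Hence \eqref{E.Max} gives
\begin{equation}\label{E.Basis}
\log^{+}|P_{i,a}(x)|_{v}\leq\mu Q\rho_{v}(\phi^{i})+M\hh_{v}(x).
\end{equation}
The functions $y^{b}\prod_{i}P_{i,a_{i}}(x_{i})$ with $b<\delta$ and $a_{i}<M$ form a basis of a subspace $V$ of $L[X]$, of dimension $\delta M^{d}$.

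(ii) Let $W\subset L[X]$ be the space of all $f'-f\cdot\psi_{T^{m}}(y)$ with $f,f'\in V$, and let $N=\dim W$. Multiply an element of $W$ by $F_{\delta}^{R^{m}}$ and divide by $F$ as a polynomial in $y$. The remainder has degree $<\delta$ in $y$ and degree $<M+DR^{m}$ in each $x_{i}$. Therefore
\[
N\leq\delta(M+DR^{m})^{d}\leq\tfrac32\dim V .
\]
The elements of $W$ come from polynomials of degree at most $nM\leq\Delta$. By $(*_{\Delta})$ we can thus find $N$ points of $X(\Delta^{-n}H)$ at which no non-zero element of $W$ vanishes simultaneously.

(iii) The identity $f'=f\cdot\psi_{T^{m}}(y)$ on $X$ is now equivalent to $N$ linear equations, one for each point, in the $2\dim V$ coordinates of $(f,f')$. By \eqref{E.Max}, \eqref{E.Basis} and \eqref{E.Sizes}, the coefficients have height at most
\[
(d\mu Q+D)H+MN\Delta^{-n}H\leq(d\mu Q+D+1)H .
\]
Lemma \ref{Siegel} provides a non-zero solution of height at most $3(d\mu Q+D+1)H+H$. Necessarily $f\neq0$.

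(iv) Let $(\bx,y)$ be as in the statement. Then $\psi_{T^{m}}(y)=f'(\bx,y)/f(\bx,y)$, and \eqref{E.Basis} shows
\[
R^{m}\hh(y)-H\leq h(\psi_{T^{m}}(y))\leq3(d\mu Q+D+1)H+H+d\mu QH+(D-1)(\hh(y)+H).
\]
So $(R^{m}-D)\hh(y)\leq4(d\mu Q+D+1)H$. Now $\mu\leq3\log_{2}S\leq3S^{1/3}$, and both $dQ$ and $D$ are at most $S^{1/3}/8$. Hence the right hand side is at most $2S^{2/3}H$. As $R^{m}-D\geq S^{2}/2$, we get $\hh(y)\leq4S^{-4/3}H\leq H/S$.
\end{proof}

\section{Small points at the bad places}\label{S.Distribution}

\subsection{} Let $v$ be a place with $\rho_{v}>0$, and $\omega_{v}$ a root of $\psi_{T}$ with $\log|\omega_{v}|_{v}=\rho_{v}$. Choose an $\F$-linear map $\ell_{v}\colon E\to\F$ with $\ell_{v}(\omega_{v})=1$ that vanishes on the open ball $\log|z|_{v}<\rho_{v}$. Put $\chi_{v}=\chi\circ\ell_{v}$, where $\chi$ is a fixed non-trivial complex character of $(\F,+)$.

We need the following form of quantitative equidistribution. The use of a regularized energy follows Favre and Rivera-Letelier \cite{FR}.

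\begin{Lemma}\label{Energy}
Let $w_{1},\dots,w_{N}$ be distinct, let $m\geq1$, and let $\gamma_{v}\geq\max_{i}\hh_{v}(w_{i})$. Let $\mathcal{V}$ be the set of places with $\rho_{v}>0$ and $\gamma_{v}\leq\rho_{v}/2$. Then
\[
\sum_{v\in\mathcal{V}}\rho_{v}\Big|\frac1N\sum_{i}\chi_{v}(w_{i})\Big|^{2}\leq2R\Big(\sum_{v}\gamma_{v}+\Big(R^{-m}+\frac{mR}{N}\Big)H(\psi)\Big).
\]
\end{Lemma}

\begin{proof}
(i) Let $\nu$ be the uniform probability measure on the $w_{i}$, and $\nu'$ its convolution with the uniform measure on $\ker\psi_{T^{m}}$. Fix any place $v$, and put $t_{0}=-mR\rho_{v}$. For real $t$, let $\nu_{t}$ and $\nu'_{t}$ be the images of our measures in the quotient of $E$ by the ball $\log|z|_{v}\leq t$, regarded as vectors in its $\ell^{2}$-space.

The probability that two independent $\nu$-random points differ in this quotient is $1-\|\nu_{t}\|^{2}$. Further, $\nu'_{t}$ is an orthogonal projection of $\nu_{t}$. Hence
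\[
\mathcal{E}_{v}\coloneqq\int_{t_{0}}^{\infty}\|\nu_{t}-\nu'_{t}\|^{2}\,dt=\mathcal{I}(\nu')-\mathcal{I}(\nu),
\]
where $\mathcal{I}(\nu)=\iint\max(\log|z-z'|_{v},t_{0})\,d\nu(z)\,d\nu(z')$.

(ii) Extend $v$ to $E(Z)$ by the Gauss norm with $\log|Z|_{v}=t_{0}$. On the unit ball, $\psi_{T}$ increases $\log|\cdot|_{v}$ by at most $R\rho_{v}$, so $|\psi_{T^{m}}(Z)|_{v}\leq1$. Let $\omega$ run through the $R^{m}$ roots of $\psi_{T^{m}}$, all of which have the same multiplicity. Then
\[
\sum_{\omega}\max(\log|z+\omega|_{v},t_{0})=\log|\psi_{T^{m}}(z+Z)|_{v}\leq\log^{+}|\psi_{T^{m}}(z)|_{v}\leq R^{m}\hh_{v}(z)+\rho_{v}.
\]
Thus $\mathcal{I}(\nu')\leq\gamma_{v}+R^{-m}\rho_{v}$. On the other hand,
\[
\mathcal{I}(\nu)\geq N^{-2}\sum_{i\neq j}\log|w_{i}-w_{j}|_{v}+t_{0}/N .
\]
By the product formula, $\sum_{v}\mathcal{E}_{v}\leq\sum_{v}\gamma_{v}+(R^{-m}+mR/N)H(\psi)$.

(iii) Let $v\in\mathcal{V}$ and $\rho_{v}/2\leq t<\rho_{v}$. By \eqref{E.Near}, $\nu_{t}$ and $\nu'_{t}$ are supported on the classes of the roots of $\psi_{T}$. There are at most $R$ such classes, and $\chi_{v}$ is constant on each. Moreover $\int\chi_{v}\,d\nu'=0$, since $\nu'$ is invariant under $\F\omega_{v}$. By Cauchy--Schwarz,
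\[
\Big|\int\chi_{v}\,d\nu\Big|^{2}\leq R\,\|\nu_{t}-\nu'_{t}\|^{2}.
\]
Integration over $t$ gives $\rho_{v}|\int\chi_{v}\,d\nu|^{2}\leq2R\,\mathcal{E}_{v}$. Since all $\mathcal{E}_{v}$ are non-negative, the lemma follows.
\end{proof}

\section{Linear relations}\label{S.Relations}

We compare two counts of the monomials in the iterates of some functions on a curve. Riemann--Roch bounds their span from above, and reduction at a bad place bounds it from below. The degree of a function is the degree of its polar divisor on the smooth projective model.

\begin{Proposition}\label{Relation}
Suppose $H=H(\psi)>0$, and put $J=2s$. Let $y_{1},\dots,y_{J}$ be regular functions on an irreducible affine curve $Y$ over $L$, whose degrees add up to at most $e\geq 1$. Let $I$ be an integer with $R^{I}>e$, and put $B=R^{2I}$. Assume that at infinitely many points of $Y$,
\[
\hh(y_{j})\leq B^{-12}H\qquad(1\leq j\leq J).
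\]
Then there are $a_{1},\dots,a_{J}\in A$ of degree $<I$, not all zero, such that $\sum_{j}\psi_{a_{j}}(y_{j})$ is constant.
\end{Proposition}

\begin{proof}
(i) Note that $B=q^{IJ}\geq4$. Put $w_{ij}=\psi_{T^{i}}(y_{j})$ for $0\leq i<I$, and $w_{\mathbf{c}}=\sum c_{ij}w_{ij}$ for $\mathbf{c}\in\F^{IJ}$. Suppose that $w_{\mathbf{c}}$ is non-constant for each $\mathbf{c}\neq0$. Then among the given points we can select a set $\Sigma$ of $N=B^{6}$ points on which each of these functions is injective.

Let $\gamma_{v}$ be $R^{I}$ times the maximum of the $\hh_{v}(y_{j})$ on $\Sigma$. It bounds each $\hh_{v}(w_{\mathbf{c}})$ on $\Sigma$. Since $J\leq R$,
\[
\sum_{v}\gamma_{v}\leq R^{I}JNB^{-12}H\leq B^{-5}H .
\]
With $\mathcal{V}$ as in Lemma \ref{Energy}, it follows that
\begin{equation}\label{E.Weight}
\sum_{v\in\mathcal{V}}\rho_{v}\geq H-2\sum_{v}\gamma_{v}>\tfrac34H .
\end{equation}

(ii) Let $\alpha_{v}(\mathbf{c})$ be the mean of $\chi_{v}(w_{\mathbf{c}})$ over $\Sigma$. We apply Lemma \ref{Energy} with $m=8I$, for which $R^{-m}=B^{-4}$ and $mR/N\leq4B^{-5}$. Summing over $\mathbf{c}\neq0$ gives
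\[
\sum_{v\in\mathcal{V}}\rho_{v}\sum_{\mathbf{c}\neq0}|\alpha_{v}(\mathbf{c})|^{2}\leq B\cdot2R\cdot3B^{-4}H\leq\frac{3H}{4B}.
\]
By \eqref{E.Weight}, some $v\in\mathcal{V}$ has $\sum_{\mathbf{c}\neq0}|\alpha_{v}(\mathbf{c})|^{2}<1/B$, and hence $\sum_{\mathbf{c}\neq0}|\alpha_{v}(\mathbf{c})|<1$. Fourier inversion now shows that the map $(\ell_{v}\circ w_{ij})_{i,j}\colon\Sigma\to\F^{IJ}$ is surjective. Choose $B$ points of $\Sigma$ with different images.

(iii) By \eqref{E.Near}, the values of the $w_{ij}/\omega_{v}$ at these points are $v$-integral. Their residues lie in a set $\Omega$ of at most $R$ elements, namely the reduction of $\omega_{v}^{-1}\ker\psi_{T}$. Points with equal residue vectors have equal images in $\F^{IJ}$, so we obtain $B$ different vectors in $\Omega^{IJ}$.

The monomials with all exponents $<R$ span the functions on $\Omega^{IJ}$. So the matrix of values of these monomials in the $w_{ij}/\omega_{v}$ has rank $B$ after reduction, and therefore over $L$.

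(iv) Each such monomial is a polynomial of degree at most $R^{I}-1$ in each $y_{j}$. Together they therefore span a space of functions on $Y$ of dimension at most $(R^{I}-1)e+1<B$. This contradicts (iii).
\end{proof}

\section{Special subgroups}\label{S.Special}

\subsection{}\label{Slopes} Let $U\subset\Ga^{n}$ be a connected subgroup of dimension $d$, and number the coordinates so that $x_{1},\dots,x_{d}$ are algebraically independent on $U$. The projection $U\to\Ga^{d}$ is surjective with finite kernel. Let $U_{i}$ be the identity component of the preimage of the $i$-th axis. Then $U=U_{1}+\dots+U_{d}$.

Each $U_{i}$ is isomorphic with $\Ga$ (\cite{Hu}, \S20), so it is parametrized by additive polynomials $(u_{1},\dots,u_{n})$ with $u_{i}\neq0$. The additive polynomials form the Ore domain $L\{\sigma\}$, where $\sigma=Z^{p}$. Let $\mathcal{D}\subset L((\sigma))$ be its skew field of fractions. We call
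\[
c_{li}=u_{l}u_{i}^{-1}\in\mathcal{D}\qquad(i\leq d<l)
\]
the \textbf{slopes} of $U$. Every non-zero homomorphism $\Ga\to U_{i}$ gives the same quotients, and by the Ore condition they determine $U_{i}$.

\begin{Lemma}\label{Lift}
Let $U$ be special, and let $P\in\Aff^{n}(L)$ be a point whose first $d$ coordinates are torsion.
\begin{enumerate}[label=$\mathrm{(\roman*)}$]
\item If $(P+U)(\varepsilon)$ is dense in $P+U$ for each $\varepsilon>0$, then $\hh(P)=0$.
\item If $P\in U$, then $P$ is torsion.
\end{enumerate}
\end{Lemma}

\begin{proof}
We may assume $d\geq1$.

(i) Fix $l>d$. The image of $P+U$ under $(x_{1},\dots,x_{d},x_{l})$ is a hypersurface as in \ref{Setting}, and it satisfies $(*_{\Delta})$ for every $\Delta$. For large $S$, take $f$ from Proposition \ref{Transfer}, and a torsion point $P'\in U$ with $f(P+P')\neq0$. Then $\hh(x_{l}(P))=\hh(x_{l}(P+P'))\leq H/S$. Now let $S\to\infty$.

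(ii) We may assume that $L$ has finite transcendence degree. By (i), $\hh(P)=0$ for every constant field, and Lemma \ref{Constants}(ii) applies.
\end{proof}

\subsection{}\label{Algebraic} Given modules $\phi$ and $\psi$, let $\F[T_{1},T_{2}]$ act on $\mathcal{D}$ by
\[
T_{1}\cdot c=c\,\phi_{T},\qquad T_{2}\cdot c=\psi_{T}\,c,
\]
with $\F$ multiplying from the left. We call $c$ \textbf{algebraic} for $(\phi,\psi)$ if it is annihilated by a non-zero polynomial. Taking the norm, we may then assume that this polynomial has coefficients in $\F_{p}$.

\begin{Lemma}\label{AlgSpecial}
Let $U\subset\phi\times\psi$ be parametrized by $(u,u')$ with $u\neq0$. If $c=u'u^{-1}$ is algebraic, then $U$ is special.
\end{Lemma}

\begin{proof}
Write the relation as $\sum_{j\leq m}\psi_{T^{j}}\,c\,\phi_{a_{j}}=0$, with $a_{j}\in\F_{p}[T]$ and $a_{m}\neq0$. By the Ore condition there are additive polynomials $\xi\neq0$ and $w_{j}$ with $\phi_{a_{j}}\xi=uw_{j}$. Then $\sum\psi_{T^{j}}u'w_{j}=0$ and $w_{m}\neq0$.

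Let $\Gamma$ be the group $\{u'(z)\mid u(z)\in\phi_{\tor}\}$. Given $z_{0}$ with $u(z_{0})$ torsion, solve $w_{m}(z)=z_{0}$. Then $\xi(z)$ is torsion, and so is each $u(w_{j}(z))$. Evaluation at $z$ shows
\[
\psi_{T^{m}}(\Gamma)\subset\sum_{j<m}\psi_{T^{j}}(\Gamma).
\]
Let $v$ be any absolute value on $L$. As $\phi_{\tor}$ is bounded, so is $\Gamma$, and $\gamma=\sup_{\Gamma}\hh_{v}$ is finite. The inclusion gives $R^{m}\gamma\leq R^{m-1}\gamma$, so $\gamma=0$. Reducing to finite transcendence degree, we get $\Gamma\subset\psi_{\tor}$ from Lemma \ref{Constants}(ii). Thus the curve $U$ has infinitely many torsion points.
\end{proof}

\begin{Lemma}\label{Generic}
Let $\phi$ and $\psi$, of ranks $s'$ and $s$, have the same transcendental $\theta$. Let $c\neq0$ be algebraic, of order $e$ in $\sigma$. Then $s'=p^{e}s$, and $\psi_{T^{m/s}}\,c=c\,\phi_{T^{m/s'}}$ for each common multiple $m$ of $s$ and $s'$. If $s=s'$, then $\psi_{a}c=c\phi_{a}$ for all $a\in A$.
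\end{Lemma}

\begin{proof}
A polynomial $\pi\in\F_{p}[T_{1},T_{2}]$ multiplies the lowest term of an element of order $j$ by $\pi(\theta^{p^{j}},\theta)$. Suppose that $\pi$ is irreducible and kills a non-zero element of order $j$. Then, up to a constant, $\pi=T_{1}^{\alpha}-T_{2}^{\beta}$, where $\beta/\alpha=p^{j}$ in lowest terms. Comparing degrees in $\sigma$, we find $\alpha s'=\beta s$. So $j$ and $\pi$ are determined by the ranks, and all other irreducible polynomials act injectively.

This $\pi$ raises the order $j$ and preserves every other order. Its image therefore contains no element of order $j$, and $\ker\pi^{2}=\ker\pi$. It follows that $\pi\cdot c=0$ and $e=j$. As $\pi$ divides $T_{1}^{m/s'}-T_{2}^{m/s}$, the first two assertions hold.

If $s=s'$, then $e=0$. For $\zeta\in\F$, the element $\zeta c-c\zeta$ lies in $\ker\pi$ and has no term of order $\leq 0$, so it vanishes.
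\end{proof}

\section{Hypersurfaces}\label{S.Hypersurfaces}

\begin{Proposition}\label{Hyper}
In the situation of \ref{Setting}, assume that $H=H(\psi)$, so that the last factor has the largest height.
\begin{enumerate}[label=$\mathrm{(\alph*)}$]
\item If $(*_{\Delta})$ holds for $\Delta=n^{8}(qD)^{100r}$, then $X$ is a coset.
\item If $(*_{\Delta})$ holds for $\Delta=n^{8}(QD)^{150r}$, then $X$ is a special coset, and the slopes of its subgroup with respect to $x_{1},\dots,x_{d}$ are algebraic.
\end{enumerate}
\end{Proposition}

\begin{proof}
(i) In (a) we may assume $D\geq2$, and we put $B_{0}=(qD)^{4r}$. In (b) we put $B_{0}=(QD)^{6r}$. In both cases $\Delta=n^{8}B_{0}^{25}$ and $B_{0}\geq9QD^{2}$, so Proposition \ref{Transfer} applies with $S=n^{3}B_{0}^{12}$.

Let $f_{0}(\bx)$ be a non-zero multiple of $F_{\delta}$ that vanishes on the projection of $X\cap\{f=0\}$. Call $\bk\in\Aff^{d}$ \textbf{good} if it is torsion and $f_{0}(\bk)\neq0$. The good points are Zariski dense, and each point of $X$ above one of them has $\hh(y)\leq B_{0}^{-12}H$.

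(ii) Fix $i\leq d$, write $\phi=\phi^{i}$, and let $\be_{i}$ be the $i$-th unit vector. Let $J=2s$. For $1\leq j\leq J$, take a good point $\bk_{j}$, an iterate $\beta_{j}$ of $\phi_{T}$, and an element $y_{j}\in\overline{L(z)}$ with
\[
F(\bk_{j}+\beta_{j}(z)\be_{i},\,y_{j})=0 .
\]
Let $Y$ be the curve with coordinate ring $L[z,y_{1},\dots,y_{J}]$. Its function field has degree at most $D^{J-1}$ over $L(z,y_{j})$. So $y_{j}$ has degree at most $D^{J}\deg\beta_{j}$ on $Y$.

For all but finitely many $z\in\phi_{\tor}$, the points $\bk_{j}+\beta_{j}(z)\be_{i}$ are good. Hence Proposition \ref{Relation} applies to $Y$ as soon as its number $B$ is at most $B_{0}$. We use two choices, each with $I$ minimal, so that $B\leq(Re)^{2}$:
\begin{alignat}{3}
\beta_{j}&=\mathrm{id},&\qquad e&=JD^{J},&\qquad B&\leq(qD)^{4r};\label{E.First}\\
\beta_{j}&=\phi_{T^{j-1}},& e&=(QD)^{J},& B&\leq(QD)^{6r}.\label{E.Second}
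\end{alignat}

(iii) We first use \eqref{E.First}, which is available in both (a) and (b). For each good $\bk$ choose a root $y_{\bk}$ of $F(\bk+z\be_{i},\,\cdot\,)$. Call a sequence of such roots free if no non-trivial sum $\sum\psi_{a_{j}}(y_{\bk_{j}})$ with $\deg a_{j}<I$ lies in $L$. By (ii), a free sequence has fewer than $J$ terms. Take a maximal one, possibly empty.

By maximality, each good $\bk$ satisfies $\psi_{a}(y_{\bk})\in w+L$, where the pair $(a,w)$ belongs to a fixed finite set and $a\neq0$. Two roots with the same pair differ by an element of $L$. Consequently there are $\eta\in\overline{L(z)}$ and a Zariski dense set of $\bk$ such that $y_{\bk}=\eta+\lambda_{\bk}$ with $\lambda_{\bk}\in L$.

Let $\mathcal{C}\subset\Aff^{d+1}$ be the curve with generic point $(z\be_{i},\eta)$. The closed set $\{P\mid P+\mathcal{C}\subset X\}$ contains all these points $(\bk,\lambda_{\bk})$, so it has a component $X'$ of dimension at least $d$. Then $X'+P=X$ for every $P\in\mathcal{C}$. Hence the stabilizer of $X$ contains $\mathcal{C}-\mathcal{C}$, and its image in $\Ga^{d}$ contains the $i$-th axis.

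As $i$ was arbitrary, the stabilizer has dimension $d$, and $X$ is a translate of its identity component $U$. This proves (a).

(iv) For (b) we use \eqref{E.Second}, with all $\bk_{j}$ equal to one good point $\bk$. By (iii), the set
\[
\{(z,y_{1},\dots,y_{J})\mid(\bk+\beta_{j}(z)\be_{i},y_{j})\in X\text{ for all }j\}
\]
is a translate of a one-dimensional group. Its component $Y$ is therefore a coset, whose subgroup is parametrized by additive polynomials $(\xi,\eta_{1},\dots,\eta_{J})$ with $\xi\neq0$.

The homomorphism $(\beta_{j}\xi\,\be_{i},\eta_{j})$ maps $\Ga$ to $U_{i}$. So $\eta_{j}=c\beta_{j}\xi$, where $c$ is the slope of $U_{i}$. Proposition \ref{Relation} gives $\sum\psi_{a_{j}}\eta_{j}=0$ with not all $a_{j}$ zero, that is,
\[
\sum_{j}\psi_{a_{j}}\,c\,\phi_{T^{j-1}}=0 .
\]
Thus $c$ is algebraic. By Lemma \ref{AlgSpecial} each $U_{i}$ is special, and so is their sum $U$.
\end{proof}

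\section{The general case}\label{S.Proof}

We return to the hypotheses of Theorem \ref{Main}.

\subsection{} Suppose that no polynomial as in (i) exists. Number the coordinates so that $x_{1},\dots,x_{d}$ are algebraically independent on $X$. For each $l>d$, take a minimal subset of them over which $x_{l}$ is algebraic. Let $X_{l}$ be the closure of the projection of $X$ to these coordinates and $x_{l}$.

If the subset is empty, $X_{l}$ is a point. Otherwise it is a hypersurface of degree at most $D$ whose equation involves each of its variables. We may then take for $y$ the variable whose module has the largest height $H\geq H_{0}$. Projection does not increase $\hh$, so $X_{l}$ satisfies $(*_{\Delta})$. By Proposition \ref{Hyper}(b), it is a translate of a special subgroup $U^{l}$.

The intersection of the preimages of the $U^{l}$ in $\Ga^{n}$ is a group with finite kernel over $\Ga^{d}$, and $X$ lies in one of its translates. So $X$ is a translate of its identity component $U$. By Lemma \ref{Lift}(ii), applied to each $U^{l}$, a point of $U$ is torsion as soon as its first $d$ coordinates are. Such points are dense in $U$, and so $U$ is special.

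With the smaller value of $\Delta$, the same argument and Proposition \ref{Hyper}(a) show that $X$ is a coset. This proves (i).

\subsection{} Write $\Delta(D)$ for the first value of $\Delta$, and put $D_{0}=D$ and $D_{j+1}=D_{j}\Delta(D_{j})$. Then $nQD_{j+1}\leq(nQD_{j})^{151r}$, so $D_{d}\leq C$, and $\Delta(D_{j})\leq C$ for $j<d$.

We start with the list $\{X\}$. At step $j$ the list has total degree at most $D_{j}$. We replace each member that is not a special coset by the components of its intersection with the hypersurface from (i). By B\'ezout's inequality the new list has total degree at most $D_{j+1}$, and it still covers $X(C^{-n}H_{0})$. After $d$ steps only special cosets remain, which proves (ii).

Discarding the cosets without torsion points gives (iii), since torsion points are dense in a torsion coset.

In (iv), $X=P+U$ is a special coset by (i). We may choose $P$ with its first $d$ coordinates zero, so that $\hh(P)=0$ by Lemma \ref{Lift}(i). Here $\overline{\F}$ is the only constant field, so $P$ is torsion by Lemma \ref{Constants}(ii).

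\begin{Proposition}\label{Description}
A connected subgroup $U$ as in \ref{Slopes} is special if and only if for each non-zero slope, $c_{li}$ is algebraic for $(\phi^{i},\phi^{l})$ or $c_{li}^{-1}$ is algebraic for $(\phi^{l},\phi^{i})$.
\end{Proposition}

\begin{proof}
By Lemma \ref{Lift}(ii), $U$ is special if and only if all $U_{i}$ are. By the same lemma, $U_{i}$ is special if and only if all its projections to the $(x_{i},x_{l})$-planes are. A projection of slope zero is an axis, hence special. For the others, the condition is sufficient by Lemma \ref{AlgSpecial}. It is necessary by Proposition \ref{Hyper}(b), with the factor of larger height placed last.
\end{proof}

\subsection{} We turn to (v). If $U$ is special, Proposition \ref{Description} and Lemma \ref{Generic} show that $\Phi(U_{i})$ has the same slopes as $U_{i}$. So $\Phi(U)=U$. For equal ranks the same argument applies to the action of each non-zero $a\in A$.

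Conversely, let $U$ be stable under $\Phi$. A point of $U$ whose first $d$ coordinates are torsion has a finite $\Phi$-orbit, because $U\to\Ga^{d}$ has finite fibers. So it is torsion, and $U$ is special. Theorem \ref{Main} is proved.

\subsection{} It remains to prove Corollary \ref{Common}. If both modules are isotrivial, each torsion module is a line over $\overline{\F}$ in $L$. Two such lines agree or meet in $0$.

Otherwise, choose $k$ such that the larger of the two heights is positive, and place that module last. After both coordinates have been rescaled, the diagonal is a line through the origin. We apply Proposition \ref{Hyper}(b) with $n=2$ and $D=1$, so that $\Delta=256\,q^{150r^{2}}$. If the line has more than $\Delta$ torsion points, then $(*_{\Delta})$ holds and the line is special. Lemma \ref{Lift}(ii), applied to each coordinate in turn, gives $\phi_{\tor}=\psi_{\tor}$.

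In this case the slope is algebraic, and in the original coordinates it equals $1$. If both modules have the same transcendental $\theta$, Lemma \ref{Generic} with $e=0$ gives $\phi=\psi$.

\section{Examples and concluding remarks}\label{S.Examples}

\begin{Example}[isotrivial factors]
If $\phi$ and $\psi$ are defined over $\overline{\F}$, every point of $\overline{\F}^{2}$ is torsion. So every plane curve over $\overline{\F}$ has infinitely many torsion points, and some hypothesis of non-isotriviality is needed in Theorem \ref{Main}.
\end{Example}

\begin{Example}[unequal ranks]
Let $\phi$ have generic characteristic, and let $\psi_{T}$ arise from $\phi_{T^{p}}$ by taking $p$-th roots of the coefficients. Then $\psi$ has the same $\theta$ as $\phi$, and $\sigma\psi_{T}=\phi_{T^{p}}\sigma$. The curve $x=y^{p}$ is special in $\phi\times\psi$, but it is not an $A$-submodule. This is the reason for the operator $\Phi$ in (v). That unequal ranks cause trouble is also pointed out in \cite{BNS}.
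\end{Example}

\begin{Example}[growth of the bounds]
Let $\phi$ be the Carlitz module and $r\geq2$. Let $\psi_{T}$ be the polynomial of degree $q^{r}$ with the same $\theta$ whose roots form a given $r$-dimensional $\F$-subspace of $\phi_{\tor}$. Then $\phi\neq\psi$, and the two modules share at least $q^{r}$ torsion points. Similarly, a curve $y=P(x)$ with $\deg P\leq D$ can be made to pass through any $D+1$ torsion points with different abscissas. So exponential growth in the rank and polynomial growth in the degree cannot be avoided.
\end{Example}

\subsection{} We have not tried to optimize the numerical constants. For a curve that is not a coset, Theorem \ref{Main}(i) bounds the number of torsion points by $n^{8}D(qD)^{100r}$, with an exponent linear in $r$. The exponent $r^{2}$ for cosets comes only from the degrees of the iterates in \eqref{E.Second}. We do not know whether it can be replaced by a multiple of $r$ in Corollary \ref{Common}.

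\begin{thebibliography}{BNS}

\bibitem[Ba]{Ba} M.~Baker, \emph{A lower bound for average values of dynamical Green's functions}, Math. Res. Lett. 13 (2006).

\bibitem[BNS]{BNS} G.~Binyamini, D.~Novikov, F.~M.~Saettone, \emph{The Pila--Zannier strategy for Drinfeld modules and Drinfeld modular curves}, arXiv:2607.19952.

\bibitem[BFT]{BFT} F.~Bogomolov, H.~Fu, Yu.~Tschinkel, \emph{Torsion of elliptic curves and unlikely intersections}, in: Geometry and Physics I, Oxford Univ. Press, 2018.

\bibitem[BZ]{BZ} E.~Bombieri, U.~Zannier, \emph{Algebraic points on subvarieties of $\mathbb{G}_m^n$}, Int. Math. Res. Notices (1995).

\bibitem[DKY]{DKY} L.~DeMarco, H.~Krieger, H.~Ye, \emph{Common preperiodic points for quadratic polynomials}, J. Mod. Dyn. 18 (2022).

\bibitem[De1]{De1} L.~Denis, \emph{G\'eom\'etrie diophantienne sur les modules de Drinfeld}, in: The Arithmetic of Function Fields, de Gruyter, 1992.

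\bibitem[De2]{De2} L.~Denis, \emph{Hauteurs canoniques et modules de Drinfeld}, Math. Ann. 294 (1992).

\bibitem[FR]{FR} C.~Favre, J.~Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. 335 (2006).

\bibitem[Gh1]{Gh1} D.~Ghioca, \emph{Equidistribution for torsion points of a Drinfeld module}, Math. Ann. 336 (2006).

\bibitem[Gh2]{Gh2} D.~Ghioca, \emph{Points of small height on varieties defined over a function field}, arXiv:math/0505001.

\bibitem[GY]{GY} C.~Gong, J.~W.~Yap, \emph{Non-Archimedean rigidity and uniformity for common preperiodic points}, arXiv:2607.19252.

\bibitem[Hu]{Hu} J.~E.~Humphreys, \emph{Linear Algebraic Groups}, Springer, 1975.

\bibitem[JY]{JY} Z.~Ji, J.~W.~Yap, \emph{Non-Archimedean rigidity and the uniform dynamical Manin--Mumford for $(\mathbb{P}^1)^n$}, arXiv:2610.40152.

\bibitem[Po]{Po} B.~Poonen, \emph{Local height functions and the Mordell--Weil theorem for Drinfeld modules}, Compositio Math. 97 (1995).

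\bibitem[RT]{RT} D.~Roy, J.~L.~Thunder, \emph{An absolute Siegel's lemma}, J. Reine Angew. Math. 476 (1996).

\bibitem[Sa]{Sa} F.~M.~Saettone, \emph{Manin--Mumford for Anderson modules}, arXiv:2612.42891.

\bibitem[Sc]{Sc} T.~Scanlon, \emph{Diophantine geometry of the torsion of a Drinfeld module}, J. Number Theory 97 (2002).

\bibitem[Sch]{Sch} W.~M.~Schmidt, \emph{Heights of points on subvarieties of $\mathbb{G}_m^n$}, in: Number Theory (Paris, 1993--1994), Cambridge Univ. Press, 1996.

\end{thebibliography}

\end{document}
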